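# Near-Optimal Eigenvalue Approximation Without Symmetry

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that $O(\epsilon^{-2}\log(1/\epsilon))$ matrix-vector products suffice to approximate all eigenvalues of an arbitrary square matrix $A$, with their algebraic multiplicities, to within $\epsilon\|A\|_F$. The error is measured against the true eigenvalues, and the bound involves no dimension, gap or condition number. Swartworth and Woodruff (STOC 2023) obtained this guarantee for symmetric matrices, and their lower bound shows that our query count is optimal up to the logarithm. The algorithm returns the Ritz values of $A$ on the span of the vectors $A^ig_j$ with $ij\le K$, where the $g_j$ are Gaussian.

We also determine, up to logarithms, the cost of computing the dominant eigenvalues of a general matrix. Finding all eigenvalues of modulus above $(1+\gamma)\sigma_{k+1}(A)$ takes $\widetilde\Theta(k/\gamma^2)$ adaptive products, compared with $\widetilde O(k/\sqrt\gamma)$ for symmetric matrices. Finally, adaptivity gives an exponential advantage once symmetry is dropped. For error $\epsilon\|A\|_F$, the optimal linear sketch has size $\exp(\Theta(1/\epsilon^2))$, and we give the tradeoff for every number of rounds.

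## 1 Introduction

Large nonsymmetric eigenvalue problems arise in stability analysis, Markov chains and control. They are usually solved by Krylov methods, which access the matrix through products $x\mapsto Ax$. For symmetric matrices, these methods and their sketching counterparts have guarantees that hold for every input [MM15, AN13, NSW22, SW23]. In particular, Swartworth and Woodruff [SW23] recover all eigenvalues to within $\epsilon\|A\|_F$ from $O(1/\epsilon^2)$ nonadaptive products, and prove that adaptive algorithms need just as many.

This paper asks what can be guaranteed with no assumption on the matrix. The difficulty is that eigenvalues are then very unstable. The $r\times r$ matrix with $r^{-1/2}$ on its subdiagonal is nilpotent and has Frobenius norm about $1$. Placing $2^{-r}r^{-1/2}$ in its top right corner moves every eigenvalue to modulus $r^{-1/2}/2$. Thus a perturbation of size $\exp(-\Theta(1/\epsilon^2))$ can move the whole spectrum by $\epsilon$. The symmetric analysis discards a tail of norm $\epsilon$ by Weyl's inequality, and that step is no longer available.

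We show that this instability makes sketches exponentially large, while it costs an adaptive algorithm at most a logarithmic factor.

### 1.1 Our Contributions

**An upper bound for every matrix.** Theorem 1 approximates the spectrum of any matrix to within $\epsilon\|A\|_F$ using $O(\epsilon^{-2}\log(1/\epsilon))$ products. The estimates are matched one to one with the eigenvalues, so none is missed and none is spurious. The algorithm never multiplies by the transpose. Table 1 compares our bounds with the symmetric case.

*Table 1: Complexity of eigenvalue approximation. The notation $\widetilde O,\widetilde\Theta$ hides logarithmic factors.*

| Task | Symmetric $A$ | Arbitrary $A$ (this paper) |
|---|---|---|
| Error $\epsilon\Vert A\Vert_F$, products | $\Theta(\epsilon^{-2})$ [SW23] | $O(\epsilon^{-2}\log(1/\epsilon))$ |
| Same, in $t$ rounds | $\Theta(\epsilon^{-2})$ [SW23] | $\exp(\Theta(\epsilon^{-2}/t))$, up to $\mathrm{poly}(1/\epsilon)$ factors |
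| Same, sketch size | $\Theta(\epsilon^{-4})$ [SW23, NSW22] | $\exp(\Theta(\epsilon^{-2}))$ |
| Eigenvalues beyond $(1+\gamma)\sigma_{k+1}$, products | $\widetilde O(k/\sqrt\gamma)$, see [MM15] | $\widetilde\Theta(k/\gamma^2)$ |

**Tight bounds for the dominant eigenvalues.** Theorem 2 finds all eigenvalues of modulus above $(1+\gamma)\sigma_{k+1}$, to within $\delta\sigma_{k+1}$, using $\widetilde O(k\gamma^{-2}\log(1/\delta))$ products. The eigenvalues may be clustered or defective. Theorem 8 shows that every randomized adaptive algorithm needs $\Omega(k\gamma^{-2}\log(\gamma/\delta))$ products, even with access to the transpose.

**The necessity of adaptivity.** Theorem 9 gives the exponential lower bounds in Table 1, already for the spectral radius. It implies that an algorithm making $\mathrm{poly}(1/\epsilon)$ products needs $\Omega(\epsilon^{-2}/\log(1/\epsilon))$ rounds. Ours uses $O(\epsilon^{-2})$ rounds. The matching upper bounds are in Appendix A.

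As in [SW23], queries are answered in exact arithmetic. The example above shows that any method needs $\Omega(1/\epsilon^2)$ bits of precision in its input. We do not analyze rounding errors, and we do not know whether the logarithm in Theorem 1 is necessary.

**Comparison with existing work.** Classical bounds for Arnoldi's method [Saa80, BER04] depend on eigenvalue separation and on measures of nonnormality, such as eigenvector condition numbers or pseudospectra. If the matrix and starting vector are both adversarial, the Ritz values can behave arbitrarily [DM12]. Fast dense algorithms [BGKS23] have backward error guarantees and read the whole matrix. We know of no earlier forward error guarantee for all matrices that uses $\mathrm{poly}(1/\epsilon)$ products.

Several of our tools are classical. Perturbation determinants and the resulting resolvent bounds are treated in [GK69, Ban04]. Singular value decay is known to force superlinear convergence of Krylov linear solvers [Nev93, Mor97]. Our starting block comes from the randomized range finder [HMT11]. Chains of length proportional to $1/j$ are familiar from exact computation of the Frobenius normal form [Ebe00], where the $j$th invariant factor has degree at most $n/j$. The main new steps in the upper bound are Lemmas 5 and 6.

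### 1.2 Additional Work on Sampling and Matrix-Vector Queries

Eigenvalue estimation by sampling is studied for symmetric matrices in [SW25, MWW26]. Spectral density estimation was extended to normal matrices in [MMSUW26]. Query bounds for linear systems appear in [DEM26]. Without the transpose, near-optimal low-rank approximation requires $n$ products [HHT26], so Theorem 1 recovers the eigenvalues in a model where such an approximation of the matrix is out of reach.

## 2 Krylov Algorithm and Proof Outline

We write $\|\cdot\|$ for the Euclidean and operator norms, $\sigma_j$ for singular values, and $A_k$ for a best rank $k$ approximation. The letters $C,c$ denote positive absolute constants. The *Ritz values* of an $n\times n$ matrix $A$ on a subspace with orthonormal basis $Q$ are the eigenvalues of $Q^*AQ$, padded with zeros to a list of length $n$.

A list $\mu_1,\dots,\mu_n$ is an *$(R,\eta)$-approximation* to the spectrum if the eigenvalues $\lambda_1,\dots,\lambda_n$, counted with algebraic multiplicity, can be ordered so that for each $i$,

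$$|\mu_i-\lambda_i|\le\eta\qquad\text{or}\qquad |\mu_i|,|\lambda_i|\le R.$$

> **Algorithm 1.** *Input:* $A\in\mathbb C^{n\times n}$ and $K\in\mathbb N$.
> 1. Draw independent standard complex Gaussian vectors $g_1,\dots,g_K$.
> 2. For each $j$, compute $A^ig_j$ for $1\le i\le\lfloor K/j\rfloor+1$.
> 3. Return the Ritz values of $A$ on $\operatorname{span}\{A^ig_j: i,j\ge1,\ ij\le K\}$.

The algorithm makes at most $K(2+\ln K)$ products in $K+1$ rounds. For real $A$, a complex product costs two real ones.

**Theorem 1.** *Let $A\in\mathbb C^{n\times n}$ be arbitrary, and let $\epsilon,\delta\in(0,1]$.*

*(a) If $K\ge C/\epsilon^2$, then with probability at least $1-e^{-cK}$ the output of Algorithm 1 satisfies $|\mu_i-\lambda_i|\le\epsilon\|A\|_F$ for all $i$, for some ordering of the eigenvalues.*

*(b) Let $k\ge1$ and $\rho>0$ satisfy $\rho\ge C\|A-A_k\|_F/\sqrt k$. If $K\ge Ck\ln(2+\|A\|/\rho)\ln(2/\delta)$, then with probability at least $0.99$ the output is a $(2\rho,\delta\rho)$-approximation.*

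With the transpose we can find a better starting block.

**Theorem 2.** *Let $k,\kappa\ge1$, $\rho>0$ and $0<\delta\le\gamma\le1$. Suppose $A\in\mathbb R^{n\times n}$ has $\sigma_{k+1}(A)\le\rho$ and $\|A\|\le\kappa\rho$. A $((1+\gamma)\rho,\delta\rho)$-approximation can be computed with probability at least $0.98$ from*

$$O\!\left(\frac{k}{\gamma^2}\log\frac2\delta\,\log\frac{2\kappa}{\gamma}\,\log(2k)+\frac{k\log n}{\sqrt\gamma}\right)$$

*products with $A$ and $A^T$.*

Both results follow from one convergence theorem. For a matrix $X$ with columns $x_1,\dots,x_b$, put

$$\mathcal K(A,X,K)=\operatorname{span}\{A^{i-1}x_j:\ i\ge1,\ 1\le j\le b,\ ij\le K\}.$$

**Theorem 3.** *Let $A=E+XZ$, where $X\in\mathbb C^{n\times b}$, $\|Z\|\le1$ and $\|E\|\le\rho$ for some $\rho>0$. Let $0<\delta\le\gamma\le1$, and suppose*

$$K\ge\frac{CD}{\gamma^2}\ln\frac2\delta,\qquad\text{where}\quad D=\sum_{j=1}^b\ln\left(\frac{10}{\gamma}\Big(1+\frac{\sigma_j(X)}{\rho}\Big)\right).$$

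*Let $U$ be a Haar random $b\times b$ unitary matrix. With probability at least $1-e^{-c\gamma K}$, the Ritz values of $A$ on every subspace containing $\mathcal K(A,XU,K)$ form a $((1+\gamma)\rho,\delta\rho)$-approximation.*

Since larger subspaces are allowed, the theorem also applies to ordinary block Arnoldi run from $X$ for $K$ steps.

### 2.1 Proof Outline

Write $\mathcal K=\mathcal K(A,XU,K)$. We cut the plane into small cells and show that each cell reaching beyond radius $(1+\gamma)\rho$ contains as many Ritz values as eigenvalues. By the argument principle, it suffices to prove one property at each point $z$ on the cell boundaries: every vector $y$ orthogonal to $(z-A)\mathcal K$ has $X^*y$ small.

Such a vector acts on the Krylov space like a left eigenvector with eigenvalue $z$. Suppose that a $d$-dimensional space of them still correlates with $X$ after $m$ steps. We then construct a bounded analytic function that vanishes to order $dm$ at infinity but is not small at $z$. The Schwarz lemma bounds $dm$, so only a small multiple of $K/m$ directions can remain at depth $m$.

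These directions vary with $z$, and we cannot afford to follow each of them. However, a random subspace of twice their dimension detects all of them, with exponentially small failure probability. We can therefore halve the block each time we double the depth. This gives the shape $ij\le K$.

## 3 Proof of Theorems 1–3

In Sections 3.1–3.4 we work in the setting of Theorem 3, rescaled so that $\rho=1$. Put $R=1+\gamma/4$. For $|\zeta|\ge R$ we have $\|(\zeta-E)^{-1}\|\le4/\gamma$. The definition of $D$ gives

$$D\ge b\ln(10/\gamma),\qquad e^D\ge10(1+\|X\|)/\gamma.\tag{1}$$

We use the following standard consequence of the Weyl and Horn inequalities [GK69]:

$$|\det(I-MN)|\le\prod_j\big(1+\sigma_j(MN)\big)\le\prod_j\big(1+\sigma_j(M)\sigma_j(N)\big).\tag{2}$$

### 3.1 Lower bounds on the perturbation determinant

Define

$$\Delta(\zeta)=\frac{\det(\zeta-A)}{\det(\zeta-E)}=\det\big(I-(\zeta-E)^{-1}XZ\big).$$

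This function is analytic for $|\zeta|>1$ and has $\Delta(\infty)=1$. By (2), $|\Delta(\zeta)|\le e^D$ for $|\zeta|\ge R$.

Let $\Lambda=C_1\gamma^{-1}D\ln(2/\delta)$ for a large constant $C_1$, so that in particular $\Lambda\ge3D$. The hypothesis on $K$ lets us assume that $\gamma K/\Lambda$ exceeds any given constant. Call $z$ *regular* if $|z|\ge1+\gamma/2$ and $|\Delta(z)|\ge e^{-\Lambda}$. Note that

$$|z|\ge1+\gamma/2\quad\Longrightarrow\quad R/|z|\le1-\gamma/6.\tag{3}$$

**Lemma 4.** *Every regular $z$ satisfies $\|(z-A)^{-1}\|\le e^{2D+\Lambda}$. Moreover, there is a grid with one vertical and one horizontal line at a coordinate in each interval $[j\delta/8,(j+1)\delta/8)$, $j\in\mathbb Z$, such that every point $z$ on its lines with $|z|\ge1+\gamma/2$ is regular.*

*Proof.* Let $B=(z-E)^{-1}XZ$. Then

$$\|(I-B)^{-1}\|\,|\det(I-B)|=\prod_{j<n}\sigma_j(I-B)\le\prod_j(1+\sigma_j(B))\le e^D.$$

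Since $(z-A)^{-1}=(I-B)^{-1}(z-E)^{-1}$ and $4/\gamma\le e^D$, the first claim follows.

For the second claim, let $\varphi(w)=e^{-D}\Delta(R/w)$. This function is analytic near the closed unit disc and bounded by $1$ on it. Its zeros in the open disc are the points $a_i=R/\lambda_i$ with $|\lambda_i|>R$. Factor

$$\varphi(w)=h(w)\prod_i\frac{w-a_i}{1-\bar a_iw},$$

where $|h|\le1$ and $h$ has no zero in the open disc. Evaluating at $0$ gives

$$\ln\frac1{|h(0)|}+\sum_i\ln\frac1{|a_i|}=D.\tag{4}$$

Let $|z|\ge1+\gamma/2$ and $w=R/z$. By (3) and Harnack's inequality, $\ln(1/|h(w)|)\le12D/\gamma$.

If $1-|a_i|<\gamma/12$, then $|w-a_i|\ge(1-|w|)/2$, and so

$$\ln\left|\frac{1-\bar a_iw}{w-a_i}\right|=\frac12\ln\left(1+\frac{(1-|a_i|^2)(1-|w|^2)}{|w-a_i|^2}\right)\le\frac{8(1-|a_i|)}{1-|w|}\le\frac{48}\gamma\ln\frac1{|a_i|}.$$

Let $\mathcal I$ index the remaining zeros. By (4), $|\mathcal I|\le12D/\gamma$. For $i\in\mathcal I$,

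$$\left|\frac{1-\bar a_iw}{w-a_i}\right|\le\frac{2|z||\lambda_i|}{|z-\lambda_i|}\le\frac{8}{|a_i|^2}\left(1+\frac1{|z-\lambda_i|}\right).$$

Summing these estimates and using (4), we obtain

$$\ln\frac1{|\Delta(z)|}\le\frac{CD}\gamma+\sum_{i\in\mathcal I}\ln\left(1+\frac1{|z-\lambda_i|}\right).\tag{5}$$

The mean of $\ln(1+1/|x-\operatorname{Re}\lambda_i|)$ over any interval of length $\delta/8$ is at most $1+\ln(32/\delta)$. Each such interval therefore contains an $x$ for which the right side of (5) is at most $\Lambda$ on the whole line $\operatorname{Re}z=x$. The horizontal lines are chosen in the same way. ∎

### 3.2 Upper bounds on the number of remaining directions

For a subspace $\mathcal S\subseteq\mathbb C^b$, with orthogonal projection $P_{\mathcal S}$, define

$$\mathcal Y(z,\mathcal S,m)=\{y\in\mathbb C^n:\ y^*(z-A)A^\ell Xs=0\text{ for all }s\in\mathcal S,\ 0\le\ell<m\}.$$

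The next lemma is deterministic.

**Lemma 5.** *Let $z$ be regular, and let $s_1\ge s_2\ge\cdots$ be the singular values of the map $y\mapsto P_{\mathcal S}X^*y$ on $\mathcal Y(z,\mathcal S,m)$. For every $d\ge1$,*

$$s_1\cdots s_d\le\exp(2\Lambda-\gamma dm/6).$$

*Proof.* We may assume $s_d>0$, so that $d\le b$. The top singular vectors give matrices $Y$ and $S$, each with $d$ orthonormal columns, lying in $\mathcal Y(z,\mathcal S,m)$ and $\mathcal S$ respectively, such that $|\det(Y^*XS)|=s_1\cdots s_d$. Put

$$F(\zeta)=Y^*(z-A)(\zeta-A)^{-1}XS,\qquad f(\zeta)=\Delta(\zeta)\det F(\zeta).$$

Then $F(z)=Y^*XS$. Expand $(\zeta-A)^{-1}=\sum_{\ell\ge0}A^\ell\zeta^{-\ell-1}$ near infinity. The first $m$ terms contribute nothing to $F$, so $f$ vanishes to order at least $d(m+1)$ at infinity.

We next show that $f$ has no poles in $|\zeta|>1$, and bound it. For $u\in\mathbb C$, let $Z_u=Z-uSY^*(z-A)$. By Sylvester's determinant identity,

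$$\det\big(I-(\zeta-E)^{-1}XZ_u\big)=\frac{\det\big(\zeta-A+uXSY^*(z-A)\big)}{\det(\zeta-E)}=\Delta(\zeta)\det\big(I_d+uF(\zeta)\big).\tag{6}$$

The left side is a polynomial in $u$ whose coefficients are analytic for $|\zeta|>1$. The coefficient of $u^d$ is $f(\zeta)$, so $f$ is analytic there.

If $|u|=1/|z|$, then $\sigma_j(Z_u)\le2+\sigma_j(A)\le3+\sigma_j(X)$. For $|\zeta|=R$, inequality (2) therefore bounds the modulus of (6) by

$$\prod_{j=1}^b\Big(1+\frac4\gamma\,\sigma_j(X)\big(3+\sigma_j(X)\big)\Big)\le e^{2D}.$$

Cauchy's estimate in $u$ gives $|f(\zeta)|\le|z|^de^{2D}$ on $|\zeta|=R$. Apply the maximum principle to $\zeta^{d(m+1)}f(\zeta)$ outside this circle. With (1) and (3), this yields

$$|\Delta(z)|\,s_1\cdots s_d=|f(z)|\le e^{2D}R^d(R/|z|)^{dm}\le e^{3D-\gamma dm/6}.$$

The lemma follows because $|\Delta(z)|\ge e^{-\Lambda}$ and $3D\le\Lambda$. ∎

### 3.3 Controlling all directions

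**Lemma 6.** *Fix a regular $z$, and let $\mathcal K=\mathcal K(A,XU,K)$. With probability at least $1-e^{-\gamma K/576}$, every $y\perp(z-A)\mathcal K$ satisfies $\|X^*y\|\le\frac\gamma8\|y\|$.*

*Proof.* Set $L=\gamma K/24$. Let $b_0=b$ and $b_{i+1}=\lfloor b_i/2\rfloor$, stopping at $0$. Let $\mathcal S_i$ be the span of the first $b_i$ columns of $U$, and let $P_i$ be the projection onto it.

For $b_i\ge1$, put $m_i=\lfloor K/b_i\rfloor\ge K/(2b_i)$ and $\mathcal Y_i=\mathcal Y(z,\mathcal S_i,m_i)$. The first $b_i$ Krylov chains all have length at least $m_i$. Hence every $y\perp(z-A)\mathcal K$ belongs to every $\mathcal Y_i$.

Apply Lemma 5 with $d=\lfloor b_i/4\rfloor+1$. Since $dm_i\ge K/8$, we have $2\Lambda\le\gamma dm_i/12$, and so

$$s_d\le e^{-\gamma m_i/12}\le\eta_i:=e^{-L/b_i}.$$

Thus there is a subspace $V_i\subseteq\mathcal S_i$ of dimension at most $\lfloor b_i/4\rfloor$, determined by $\mathcal S_i$, such that

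$$\operatorname{dist}(P_iX^*y,V_i)\le\eta_i\|y\|\qquad\text{for all }y\in\mathcal Y_i.\tag{7}$$

Let $\theta_i=e^{-L/(4b_i)}$. We claim that, except with probability $7^{b_i}e^{-L/12}$,

$$\|P_{i+1}v\|\ge\theta_i\|v\|\qquad\text{for all }v\in V_i.\tag{8}$$

If $V_i=\{0\}$ there is nothing to prove, so assume $b_i\ge4$ and write $b'=b_{i+1}$. Given $\mathcal S_i$, the space $\mathcal S_{i+1}$ is a uniformly random $b'$-dimensional subspace of it. For a fixed unit vector $v\in\mathcal S_i$, the variable $\|P_{i+1}v\|^2$ has law $\mathrm{Beta}(b',b_i-b')$. This is the law of the $b'$th smallest of $b_i-1$ independent uniform variables, so

$$\Pr\big[\|P_{i+1}v\|\le2\theta_i\big]\le2^{b_i}(2\theta_i)^{2b'}.$$

The real dimension of $V_i$ is at most $b'$, so its unit sphere has a $\theta_i$-net of size at most $(3/\theta_i)^{b'}$. If (8) fails, some net point has projection of norm at most $2\theta_i$. Since $b_i/3\le b'\le b_i/2$, this has probability at most

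$$2^{b_i}(12\theta_i)^{b'}\le7^{b_i}\theta_i^{b_i/3}=7^{b_i}e^{-L/12}.$$

This proves the claim. The total failure probability over all $i$ is at most $2\cdot7^be^{-L/12}\le e^{-L/24}$.

Assume (8) for all $i$. Let $y\perp(z-A)\mathcal K$ be a unit vector, and put $p_i=P_iX^*y$. By (7), there is $v\in V_i$ with $\|p_i-v\|\le\eta_i$. Since $p_{i+1}=P_{i+1}p_i$, (8) gives $\theta_i\|v\|\le\|p_{i+1}\|+\eta_i$. Therefore

$$\|p_i\|\le\theta_i^{-1}\big(\|p_{i+1}\|+2\eta_i\big).$$

The last $p_i$ is zero, and $\sum_{\ell\le i}1/b_\ell\le2/b_i$. Unrolling the recursion gives

$$\|X^*y\|=\|p_0\|\le2\sum_i\eta_i\prod_{\ell\le i}\theta_\ell^{-1}\le2\sum_ie^{-L/(2b_i)}\le2\sum_{i\ge0}e^{-2^iL/(2b)}.$$

By (1) we may assume $L/(2b)\ge4\ln(10/\gamma)$, and then the right side is at most $\gamma/8$. ∎

### 3.4 Proof of Theorem 3

The closed cells of the grid in Lemma 4 have diameter less than $\delta/2\le\gamma/2$. Call a cell *outer* if it meets $\{1+\gamma<|z|\le\|A\|\}$, and let $\Gamma$ be the union of the boundaries of the outer cells. Every point of $\Gamma$ is regular, and $\Gamma$ does not depend on $U$.

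Since $\|A\|\le e^D$, there are at most $Ce^{2D}/\delta^2$ outer cells. Hence $\Gamma$ contains an $e^{-2\Lambda}$-net of size at most $e^{3\Lambda}$. With probability at least $1-e^{-c\gamma K}$, the conclusion of Lemma 6 holds at every net point. Assume this event.

We first extend the bound to all of $\Gamma$. Let $z\in\Gamma$, let $z_0$ be a nearest net point, and let $y\perp(z-A)\mathcal K$. The vector

$$y_0=(z_0-A)^{-*}(z-A)^*y=y+\overline{(z-z_0)}\,(z_0-A)^{-*}y$$

is orthogonal to $(z_0-A)\mathcal K$. By Lemma 4, $\|y_0-y\|\le e^{-D}\|y\|$. Using (1),

$$\|X^*y\|\le\frac\gamma8\|y_0\|+e^{-D}\|X\|\|y\|\le\frac\gamma4\|y\|.$$

Since $A=E+XZ$, every nonzero $y\perp(z-A)\mathcal K$ therefore satisfies

$$|y^*Ay|\le(1+\gamma/4)\|y\|^2<|z|\,\|y\|^2.\tag{9}$$

Now let $Q$ be an orthonormal basis of a subspace containing $\mathcal K$, and complete it to a unitary matrix $[Q,Q_\perp]$. Let $\mu_1,\dots,\mu_n$ be the padded Ritz values. Jacobi's complementary minor identity gives

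$$\frac{\prod_i(z-\mu_i)}{\prod_i(z-\lambda_i)}=\det\Phi(z),\qquad\Phi(z)=z\,Q_\perp^*(z-A)^{-1}Q_\perp.\tag{10}$$

Take $z\in\Gamma$ and $v\ne0$, and put $y=(z-A)^{-*}Q_\perp v$. Then $y\perp(z-A)\mathcal K$, and by (9),

$$\operatorname{Re}\,v^*\Phi(z)v=|z|^2\|y\|^2-\operatorname{Re}\big(z\,\overline{y^*Ay}\big)>0.$$

Thus $(1-s)\Phi(z)+sI$ is invertible for all $s\in[0,1]$ and $z\in\Gamma$. It follows that $\det\Phi$ has no zero on $\Gamma$ and has winding number zero around each outer cell.

By (10) and the argument principle, each outer cell contains equally many Ritz values and eigenvalues, all in its interior. Pair them within each cell. Every eigenvalue and Ritz value has modulus at most $\|A\|$, so those left over have modulus at most $1+\gamma$. Pair them arbitrarily. ∎

### 3.5 Proof of Theorems 1 and 2

*Proof of Theorem 1.* Assume $A\ne0$. Fix $k\ge1$, put $\tau=\|A-A_k\|_F/\sqrt k$, and let $b=C_2k$ for a large integer constant $C_2$. Let $V$ hold the top $\min(2k,n)$ right singular vectors of $A$, and put $A'=A(I-VV^*)$. Then $\|A'\|\le\tau$ and $\|A'\|_F\le\sqrt k\,\tau$.

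Let $G=[g_1,\dots,g_b]/\sqrt b$. By standard Gaussian estimates [HMT11, Ver18], with probability at least $1-e^{-cb}$ the singular values of $V^*G$ lie in $[1/2,2]$ and

$$\|A'G\|\le C\big(\|A'\|+\|A'\|_F/\sqrt b\big)=O(\tau).$$

On this event, define

$$X=2AG,\qquad Z=\tfrac12(V^*G)^+V^*,\qquad E=A'-A'G(V^*G)^+V^*,$$

where $+$ denotes the pseudoinverse. Then

$$A=E+XZ,\qquad\|Z\|\le1,\qquad\|E\|\le C_3\tau,\qquad\sigma_j(X)\le4\sigma_j(A)+C_3\tau.\tag{11}$$

For an independent Haar unitary $U$, the matrix $GU$ has the same law as $G$. We may therefore analyze Algorithm 1 with $GU$ in place of $G$. When $b\le K$, its subspace then contains $\mathcal K(A,XU,K)$. We apply Theorem 3 conditionally on $G$, with $\gamma=1$.

For (b), we have $\rho\ge C_3\tau$, and (11) gives $D=O(k\ln(2+\|A\|/\rho))$. The claim follows.

For (a), take $\delta=1$ and $\rho=C_3\|A\|_F/\sqrt k$. Since $\sum_{j\le b}\sigma_j(A)\le\sqrt b\,\|A\|_F$, (11) gives $D=O(k)$. We can thus take $k=\lfloor c_0K\rfloor$ for a small constant $c_0$. The output is a $(2\rho,\rho)$-approximation, so every matched pair is within $4\rho=O(\|A\|_F/\sqrt K)$. ∎

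*Proof of Theorem 2.* By [MM15, Theorem 1], $O(k\gamma^{-1/2}\log n)$ products with $A$ and $A^T$ give a matrix $B$ with $k$ orthonormal columns such that, with probability at least $0.99$,

$$\|A-BB^TA\|\le(1+\gamma/4)\,\sigma_{k+1}(A).$$

Apply Theorem 3 with $X=\kappa\rho B$ and $Z=B^TA/(\kappa\rho)$, and with $(1+\gamma/4)\rho$, $\gamma/2$, $\delta/2$ in place of $\rho,\gamma,\delta$. Here $D=O(k\log(2\kappa/\gamma))$, and computing the Ritz values takes $O(K\log(2k))$ products. The conclusion follows from $(1+\gamma/4)(1+\gamma/2)\le1+\gamma$. ∎

## 4 Lower bounds for nonsymmetric matrices

In this section a query is a product of $A$ or $A^T$ with a real vector. Queries in the same round are chosen together. Both of our lower bounds hide one scalar in the middle of a long chain of random matrices, and then make the spectrum depend on whether that scalar is zero.

Let $O_1,\dots,O_t,O_1',\dots,O_t'$ be Haar random $N\times N$ orthogonal matrices, and let $W$ be an $N\times N$ standard Gaussian matrix, all independent. Put

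$$x=O_t\cdots O_1e_1,\qquad y=O'_t\cdots O'_1e_1.$$

Call this distribution $\mathcal D_1$. To obtain $\mathcal D_0$, replace $W$ by $W-(y^TWx)yx^T$. The scalar $\xi=y^TWx$ is standard normal under $\mathcal D_1$ and zero under $\mathcal D_0$.

The next lemma is a pointer-chasing argument. Like the lower bounds in [BHSW20, SW23], it uses the rotational invariance that remains after conditioning on past answers.

**Lemma 7.** *Suppose an algorithm runs for $t$ rounds and, for each of these $2t+1$ matrices, makes at most $q$ products in total with the matrix and its transpose. If $N\ge100tq$, its transcripts under $\mathcal D_0$ and $\mathcal D_1$ are within $0.1$ in total variation. The same holds for $q\le N^2/30$ nonadaptive linear measurements of all the matrices jointly.*

*Proof.* We may assume that the algorithm is deterministic. All expectations are under $\mathcal D_1$.

Let $x_i=O_i\cdots O_1e_1$, with $x_0=e_1$. For $i\le t$, let $S_i$ be the span of the vectors sent to $O_i$ and the answers received from $O_i^T$ during the first $i-1$ rounds. Let $S_{t+1}$ be the span of all vectors sent to $W$. Each space has dimension at most $q$, and $S_1=\{0\}$.

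Condition on the first $i-1$ rounds and on every matrix except $O_i$. This fixes $x_{i-1}$, $S_i$ and $O_i|_{S_i}$. It also fixes the queries of round $i$, and hence $S_{i+1}$. The restriction of $O_i$ to $S_i^\perp$ is a uniformly random isometry onto $(O_iS_i)^\perp$. Thus $x_i$ equals $O_iP_{S_i}x_{i-1}$ plus a uniform point on a centered sphere of radius at most $1$, in a subspace of dimension at least $N-q$. Consequently

$$\mathbb E\|P_{S_{i+1}}x_i\|^2\le\mathbb E\|P_{S_i}x_{i-1}\|^2+\frac q{N-q}.$$

By induction, $\mathbb E\|P_{S_{t+1}}x\|^2\le tq/(N-q)$. The same bound holds for $y$ and the span $S'$ of the vectors sent to $W^T$.

Now condition on the orthogonal matrices, whose law is the same in both cases. The remaining answers are linear measurements of $W\in\mathbb R^{N^2}$. Orthonormalize the measurements in order, obtaining matrices $M_j$ and answers $\omega_j=\langle M_j,W\rangle$. Let $a_j=\langle M_j,yx^T\rangle$. By appending independent dummy Gaussian answers with $a_j=0$, we may assume that the number of answers is fixed. Put

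$$\alpha=\sum_ja_j^2\le\|P_{S_{t+1}}x\|^2+\|P_{S'}y\|^2,\qquad\nu=\sum_ja_j\omega_j.$$

Under $\mathcal D_1$ the $\omega_j$ are independent standard normals, and $a_j$ depends only on earlier answers. So $\mathbb E\nu^2=\mathbb E\alpha$.

Under $\mathcal D_0$, the density of a transcript with $\alpha<1$ is the $\mathcal N(0,I-aa^T)$ density at $\omega$. Indeed, the conditional density of each answer is the same as if the realized measurements had been fixed in advance. The likelihood ratio is therefore

$$(1-\alpha)^{-1/2}\exp\left(-\frac{\nu^2}{2(1-\alpha)}\right),$$

which is at least $1-\nu^2$ when $\alpha\le1/2$. Hence the total variation distance is at most

$$\Pr[\alpha>1/2]+\mathbb E\nu^2\le3\,\mathbb E\alpha\le\frac{6tq}{N-q}<0.1.$$

For nonadaptive linear measurements, the $M_j$ are fixed and $\mathbb E\alpha\le q/N^2$, so the same calculation applies. ∎

We now place the chain in a loop. Let

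$$(T_1,\dots,T_{2t+1})=\Big(O_1,\dots,O_t,\ \frac{W}{3\sqrt N},\ O_t'^T,\dots,O_1'^T\Big).$$

Given a square matrix $J$, vectors $f,h$ and a weight $\beta>0$, define $A$ to map $(v,w_0,\dots,w_{2t+1})$, where $w_i\in\mathbb R^N$, to

$$v'=Jv+f\,e_1^Tw_{2t+1},\qquad w_0'=e_1h^Tv,\qquad w_i'=\beta T_iw_{i-1}\quad(i\ge1).$$

A query to $A$ or $A^T$ can be answered with one product with each $T_i$ or its transpose. Taking a Schur complement gives

$$\det(\zeta-A)=\zeta^{(2t+2)N}\det(\zeta-J)\left(1-\frac{\beta^{2t+1}\xi}{3\sqrt N\,\zeta^{2t+2}}\;h^T(\zeta-J)^{-1}f\right).\tag{12}$$

Call an instance *typical* if all $\|T_i\|\le1$ and, under $\mathcal D_1$, also $|\xi|\ge0.01$. For $N\ge100$, the standard Gaussian norm bound shows that an instance is typical with probability at least $0.99$. Under the hypotheses of Lemma 7, no algorithm can therefore identify the distribution with probability $2/3$ on every typical instance.

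**Theorem 8.** *Let $k\ge1$, $0<\gamma\le c$ and $0<\delta\le\gamma/2$, and put $t=\lfloor k\ln(\gamma/\delta)/(20\gamma^2)\rfloor$. There is $n=O(t^3)$ such that the following holds. An algorithm that computes a $(1+\gamma,\delta)$-approximation with probability $2/3$, for every $A\in\mathbb R^{n\times n}$ with $\sigma_{k+1}(A)\le1$ and $\|A\|\le110$, must make more than $t$ queries.*

*Proof.* Take $N=100t^2$ and $\beta=1$. Set $\lambda=1+2\gamma$, $s=\sqrt{\lambda^2-1}$ and $p=\lceil1/\gamma\rceil$.

We build $J$ from $k$ identical units. A unit has coordinates $v_1,\dots,v_{p+1}$ and a scalar input $u_0$, and is updated by

$$u_i=sv_i+\lambda u_{i-1},\qquad v_i'=\lambda v_i+su_{i-1}\quad(1\le i\le p),\qquad v_{p+1}'=u_p.$$

The input of the first unit is $e_1^Tw_{2t+1}$. The input of each later unit is the coordinate $v_{p+1}$ of the preceding unit, and $h^Tv$ is that coordinate of the last unit. Then $J$ is triangular. Solving $v'=\zeta v$ gives $u_i=u_{i-1}(\lambda\zeta-1)/(\zeta-\lambda)$, so

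$$\det(\zeta-J)=\zeta^k(\zeta-\lambda)^{pk},\qquad h^T(\zeta-J)^{-1}f=\zeta^{-k}\left(\frac{\lambda\zeta-1}{\zeta-\lambda}\right)^{pk}.$$

We first check the singular values. The identity $v_i'^2-u_i^2=v_i^2-u_{i-1}^2$ telescopes within each unit. On a typical instance, every real vector $\mathbf z$ thus satisfies

$$\|A\mathbf z\|^2\le\|\mathbf z\|^2+2\sum_{\text{units}}u_p^2.$$

The $k$ linear functionals $u_p$ depend on disjoint sets of coordinates, and each has squared norm $2\lambda^{2p}-1\le2e^8$. Hence $\sigma_{k+1}(A)\le1$ and $\|A\|\le110$.

By (12), the nonzero eigenvalues are the nonzero roots of

$$(\zeta-\lambda)^{pk}\,\zeta^{k+2t+2}=\frac{\xi}{3\sqrt N}(\lambda\zeta-1)^{pk}.$$

Under $\mathcal D_0$, the number $\lambda$ is an eigenvalue, so a correct output contains a point within $\delta$ of $\lambda$.

Now take a typical instance of $\mathcal D_1$, and suppose that a root $\zeta$ has $|\zeta-\lambda|\le2\delta$. Then $|\lambda\zeta-1|\ge3\gamma$ and $|\zeta|\le e^{3\gamma}$. Writing $H=k\ln(\gamma/\delta)/\gamma$, the equation forces

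$$H\le3\gamma(k+2t+2)+\ln(3000t).$$

We have $6\gamma t\le0.3H$, $t\le H^2$ and $H\ge(k\ln2)/\gamma$. So the inequality is false when $\gamma$ is small enough. Thus no eigenvalue lies within $2\delta$ of $\lambda$. Since $\lambda-\delta>1+\gamma$, a correct output contains no point within $\delta$ of $\lambda$.

The algorithm therefore distinguishes $\mathcal D_0$ from $\mathcal D_1$. If it made at most $t$ queries, this would contradict Lemma 7 with $q=t$. ∎

**Theorem 9.** *Let $\epsilon\le c$, and consider estimating the spectral radius of every real square matrix $A$ to within $\epsilon\|A\|_F$, with probability $2/3$. An algorithm with $t$ rounds needs at least $2^{c/(\epsilon^2t)}/(200t)$ queries. A linear sketch needs at least $2^{c/\epsilon^2}$ measurements.*

*Proof.* Let $r=\lfloor1/(400\epsilon^2)\rfloor\ge9$ and $N=\lfloor2^{r/(t+1)}\rfloor$. The query bound is trivial if $t>r$ or $N<100$, so assume otherwise.

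Let $J$ be the $r\times r$ lower shift, and take $f=e_1$, $h=e_r$ and $\beta=N^{-1/2}$. Then $h^T(\zeta-J)^{-1}f=\zeta^{-r}$. A typical instance has $\|A\|_F^2\le r+2t+2\le5r$, so $\epsilon\|A\|_F<1/8$.

By (12), $A$ is nilpotent under $\mathcal D_0$. On a typical instance of $\mathcal D_1$, its spectral radius is

$$\big(N^{-(t+1)}|\xi|/3\big)^{1/(r+2t+2)}\ge1/4.$$

The estimate thus distinguishes the two distributions. Lemma 7 shows that more than $N/(100t)$ queries are needed. Taking $t=1$, it also shows that a linear sketch needs more than $N^2/30$ measurements. ∎

## References

[AN13] A. Andoni and H. L. Nguyen. Eigenvalues of a matrix in the streaming model. *SODA*, 2013.

[Ban04] O. F. Bandtlow. Estimates for norms of resolvents and an application to the perturbation of spectra. *Math. Nachr.*, 2004.

[BER04] C. Beattie, M. Embree and J. Rossi. Convergence of restarted Krylov subspaces to invariant subspaces. *SIAM J. Matrix Anal. Appl.*, 2004.

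[BGKS23] J. Banks, J. Garza-Vargas, A. Kulkarni and N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. *Found. Comput. Math.*, 2023.

[BHSW20] M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth. The gradient complexity of linear regression. *COLT*, 2020.

[DEM26] M. Dereziński, E. N. Epperly and R. A. Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.

[DM12] J. Duintjer Tebbens and G. Meurant. Any Ritz value behavior is possible for Arnoldi and for GMRES. *SIAM J. Matrix Anal. Appl.*, 2012.

[Ebe00] W. Eberly. Asymptotically efficient algorithms for the Frobenius form. Technical report, University of Calgary, 2000.

[GK69] I. C. Gohberg and M. G. Krein. *Introduction to the Theory of Linear Nonselfadjoint Operators*. AMS, 1969.

[HHT26] D. Halikias, M. E. Hochstenbach and A. Townsend. Transpose-free linear algebra. arXiv:2606.01335, 2026.

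[HMT11] N. Halko, P.-G. Martinsson and J. A. Tropp. Finding structure with randomness. *SIAM Review*, 2011.

[MM15] C. Musco and C. Musco. Randomized block Krylov methods for stronger and faster approximate singular value decomposition. *NeurIPS*, 2015.

[MMSUW26] C. Musco, C. Musco, R. Shah, J. Urschel and N. West. Spectral density estimation for normal matrices. arXiv:2605.31430, 2026.

[Mor97] I. Moret. A note on the superlinear convergence of GMRES. *SIAM J. Numer. Anal.*, 1997.

[MWW26] N. Menand, E. Waingarten and D. P. Woodruff. Dimension-free $\ell_2^2$-sampling algorithms for eigenvalue estimation. arXiv:2612.02178, 2026.

[Nev93] O. Nevanlinna. *Convergence of Iterations for Linear Equations*. Birkhäuser, 1993.

[NSW22] D. Needell, W. Swartworth and D. P. Woodruff. Testing positive semidefiniteness using linear measurements. *FOCS*, 2022.

[Saa80] Y. Saad. Variations on Arnoldi's method for computing eigenelements of large unsymmetric matrices. *Linear Algebra Appl.*, 1980.

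[SW23] W. Swartworth and D. P. Woodruff. Optimal eigenvalue approximation via sketching. *STOC*, 2023.

[SW25] W. Swartworth and D. P. Woodruff. Tight sampling bounds for eigenvalue approximation. *SODA*, 2025.

[Ver18] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

## A Upper bounds for few rounds and for sketches

Here we show that the exponents in Theorem 9 are correct up to constants.

**Proposition 10.** *With probability at least $0.9$, all eigenvalues of a real matrix $A$ can be approximated to within $\epsilon\|A\|_F$ from either of the following:*

*(a) $t\epsilon^{-2}\exp(O(1+\epsilon^{-2}/t))$ products with $A$, made in $t\ge2$ rounds;*

*(b) the sketch $GAG^T$, where $G$ is Gaussian with $\exp(O(1/\epsilon^2))$ rows. This sketch can be computed in one round.*

*Proof.* Normalize $\|A\|_F=1$, and put $\rho=\epsilon/4$. Apply Lemma 4 with $\gamma=\delta=1$, $X=AV$ and $Z=V^*$, where $V$ holds the top $\min(n,\lceil16/\epsilon^2\rceil)$ right singular vectors. Here $D=O(1/\epsilon^2)$. Undoing the rescaling, we obtain a grid whose cells have diameter at most $\rho/2$, such that

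$$\|(z-A)^{-1}\|\le M:=e^{C/\epsilon^2}$$

on the boundary of every cell that meets $\{|z|>2\rho\}$. As in Section 3.4, it suffices to produce a list with the correct count in each of these cells.

(a) Let $G$ have $b$ Gaussian columns, and let $P_\ell$ project onto the orthogonal complement of the range of $[AG,\dots,A^\ell G]$, with $P_0=I$. By (11), with probability at least $0.9$ we have $\|P_\ell A\|\le C/\sqrt b$ for all $\ell\ge1$. Choose $b$ just large enough that this bound is at most $\theta\rho$, where $\theta=\frac14M^{-1/(t-1)}$.

For $z$ on one of the cell boundaries, put $B=A(z-A)^{-1}$. Since $B=(A+AB)/z$ and $P_{\ell+1}A=P_{\ell+1}AP_\ell$, we have

$$\|P_{\ell+1}B\|\le\theta\,(1+\|P_\ell B\|).$$

Hence $\|P_{t-1}B\|\le1/3+\theta^{t-1}M<1$. In $t$ rounds we can compute the Ritz values on the range of $[AG,\dots,A^{t-1}G]$. For this space, the matrix in (10) is $\Phi(z)=I+Q_\perp^*BQ_\perp$, which has positive definite Hermitian part. The argument principle gives the correct counts.

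(b) We use the estimator of [SW23] with a larger sketch. Let $\eta=c/M$ and $k=\lceil C\eta^{-4}\rceil$. We may assume $k\le n$, since otherwise $G$ and the sketch determine $A$. Let $G\in\mathbb R^{k\times n}$ have independent $\mathcal N(0,1/k)$ entries, and output the eigenvalues of

$$S=GAG^T-\tfrac1k\operatorname{Tr}(GAG^T)\,I,$$

padded with zeros.

Split the singular value decomposition as $A=A^{(1)}+A^{(2)}$, with $\operatorname{rank}A^{(1)}\le\eta^{-2}$ and $\|A^{(2)}\|\le\eta$. For fixed unit vectors $u,v$, the quantity $u^TGA^{(2)}G^Tv$ is a quadratic form in the entries of $G$ with matrix $uv^T\otimes A^{(2)}$. The Hanson–Wright inequality and a net argument [Ver18] give, with probability at least $0.95$,

$$\big\|GA^{(2)}G^T-\tfrac1k\operatorname{Tr}(A^{(2)})\,I\big\|=O(\eta+k^{-1/2})=O(\eta).$$

With probability at least $0.95$, $G$ is also within $\eta$ of an isometry on the joint span of the rows and columns of $A^{(1)}$. In that case $\frac1k|\operatorname{Tr}(GA^{(1)}G^T)|=O(\eta)$, and so $\|S-GA^{(1)}G^T\|=O(\eta)$.

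It follows that $S\oplus0$ is orthogonally similar to $A+F$ for some $F$ with $\|F\|=O(\eta)<1/M$. For $0\le s\le1$, the resolvent bound keeps the eigenvalues of $A+sF$ off the cell boundaries. The count in each cell is therefore the same for $S\oplus0$ as for $A$. ∎
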